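\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{MainThm}{Theorem}
\newtheorem*{MainCor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
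\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\thetabar}{\overline{\theta}}

\title[Residually dihedral $2$-adic representations over CM fields]{Modularity of nearly ordinary $2$-adic residually dihedral Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a two dimensional, nearly ordinary $2$-adic Galois representation of regular weight over a CM field is modular if its reduction is dihedral and satisfies a genericity condition. The reduction is not assumed to be modular, nor to descend to a totally real field, and it may be induced from a quadratic extension that is not CM. We realize it in the Jacobian of a hyperelliptic curve whose modularity follows from congruences at odd primes.
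\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Allen \cite{All} proved that a totally odd, nearly ordinary $2$-adic representation $\rho$ of regular weight over a totally real field $F$ is modular when $\rhobar$ is irreducible with solvable image. There is one proviso: if $\rhobar$ is induced from a CM extension $L/F$, some place above $2$ must not split in $L$. Modularity of $\rhobar$ is not a hypothesis. It is supplied by a theta series of weight one, which moves to cohomological weight in a Hida family.

Over $\Q$ much more is now known. After work of Tung \cite{Tun} and Thorne \cite{Tho}, the preprint \cite{OA1} treats all odd, regular, de Rham $2$-adic representations. Over totally real fields, Thorne proves potential modularity for potentially crystalline ordinary representations of weight two with any reduction \cite{Tho}, and Dotto and Thorne treat residually reducible representations at odd primes \cite{DT}.

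Over an imaginary CM field the starting point of Allen's theorem is missing. A dihedral $\rhobar$ still lifts to an automorphic Artin representation, but no method is known to produce from it a congruent cohomological one. Allen, Khare and Thorne \cite{AKT} extend Allen's theorem to CM fields for decomposed generic $\rhobar$ that extend to the maximal totally real subfield and satisfy a stronger form of his condition at $2$. They also prove modularity of many representations into $\GL_2(\mathbb{F}_2)$, and of many elliptic curves; see \cite{CN,OA2} for later results on elliptic curves. Our main result allows dihedral groups of every order and has no descent hypothesis. The terms used in it are recalled under Notation below.

\begin{MainThm}
Let $F$ be a CM field or a totally real field, and let $\rho:G_F\to\GL_2(\Qbar_2)$ be continuous and unramified at almost all places. Assume:
\begin{enumerate}
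\item for each $v|2$ we have $\rho|_{G_v}\cong\left(\begin{smallmatrix}\chi_v&*\\&\chi'_v\end{smallmatrix}\right)$, and there are integers $a_\tau<b_\tau$, indexed by the embeddings $\tau:F_v\to\Qbar_2$, such that $\chi_v(y)=\prod_\tau\tau(y)^{-a_\tau}$ and $\chi'_v(y)=\prod_\tau\tau(y)^{-b_\tau}$ for $y\in F_v^\times$ near $1$;
\item $\rhobar$ is absolutely irreducible with solvable image, so that its projective image is dihedral of order $2n$ with $n$ odd;
\item the restriction of $\rhobar$ to $F(\zeta_n+\zeta_n^{-1})$ is irreducible and decomposed generic.
\end{enumerate}
Then $\rho$ is modular, that is, $\rho\cong r_\iota(\pi)$ for a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$.
\end{MainThm}

Let $L/F$ be the quadratic extension from which $\rhobar$ is induced. Nothing is assumed about the splitting of $2$ in $L$, or about $\det\rho$. If $F$ is imaginary, the irreducibility in (3) holds whenever $L$ is not CM. This is exactly the case in which automorphic induction from $L$ gives no regular algebraic representation. The genericity in (3) holds whenever $n$ has a prime factor $\ge[F:\Q]$, cf.\ \ref{autogeneric}. In particular we obtain the following.

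\begin{MainCor}
Let $F$ be imaginary quadratic and let $\rho$, continuous and unramified at almost all places, satisfy \textup{(1)} and \textup{(2)}. Suppose that $L\neq F(\sqrt m)$ for every positive divisor $m\equiv1\pmod 4$ of $n$. Then $\rho$ is modular. The supposition holds, for instance, if $L$ is not biquadratic over $\Q$, or if $n=3$.
\end{MainCor}

One expects the theorem to hold without (3), and we do not prove this. In particular, for totally real $F$ the theorem trades Allen's oddness and splitting hypotheses for (3), and does not contain his result. Genericity is needed only for the local-global compatibility that we quote from \cite{ACC}. The field $F(\zeta_n+\zeta_n^{-1})$ is the one over which our curves acquire their automorphisms.

\subsection*{Strategy}
We must find one modular lift of $\rhobar$, and then pass from it to $\rho$.

Let $T$ be a one dimensional torus with constant $n$-torsion. By Kummer theory, the character of $G_L$ inducing $\rhobar$ comes, up to twist, from a point $r\in T(L)$. Let $h$ be a function on $T$ vanishing at $r$ and its conjugate. The cohomology of the curve $y^2=h(x^n)$ breaks into planes $V_\chi$, indexed by the characters of $T[n]$. Modulo $2$ the square root disappears, and for faithful $\chi$ what remains of $V_\chi$ is $\rhobar$. Modulo the primes dividing $n$, the $V_\chi$ are linked by congruences to the elliptic curve $V_1$, whose $5$-torsion is accessible by \cite{AKT}. Closely related curves appear in \cite{TTV}. Propagating modularity along such congruences is an idea of Darmon \cite{Dar}, recently developed over totally real fields in \cite{MPV}.

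This construction needs a base change after which $2$ splits in $L$, and the lifting theorems of \cite{All,AKT} do not cover that situation. We therefore prove a suitable one, \ref{lifting}, by the connectivity method of Skinner and Wiles \cite{SW}. Like Dotto and Thorne \cite{DT}, we apply that method to patched deformation spaces. The obstacle, identified in \cite{All}, is that the dihedral locus is a union of components and may separate the others. We show by a first order calculation that, once enough auxiliary primes are added, the component of $\rho$ meets the Steinberg locus above $p$ outside the dihedral locus. Inside the Steinberg locus the dihedral locus has large codimension. We also use the twisting torus of Khare and Wintenberger \cite{KW}, ultrafilter patching as in \cite{Sch,Pan}, non-neat levels as in \cite{AKT}, and Taylor's Ihara avoidance \cite{Tay} in the form given in \cite{ACC}.

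\subsection*{Outline}
In \S\ref{s:def} we construct the deformation spaces, and in \S\ref{s:mod} the complexes of modular forms that live on them. The auxiliary primes are chosen in \S\ref{s:aux}. The lifting theorem is proved in \S\ref{s:pro}. These sections treat all primes $p$, since the chain of congruences needs them. In \S\ref{s:main} we prove residual modularity and deduce the theorem and its corollary.

\subsection*{Notation and conventions}
CM fields are imaginary. Uniformizers correspond to geometric Frobenius elements, and we regard characters of $G_v=G_{F_v}$ as characters of $F_v^\times$. The cyclotomic character is $\epsilon$. For $\iota:\Qbar_p\cong\mathbb{C}$, we write $r_\iota(\pi)$ for the representation attached to $\pi$ in \cite{HLTT}. A $p$-adic representation is \emph{nearly ordinary} if it satisfies (1) with $p$ in place of $2$. A mod $p$ representation is \emph{decomposed generic} if there is a prime $\ell\ne p$, totally split in $F$, such that at each $v|\ell$ it is unramified and the ratio of its Frobenius eigenvalues is not $\ell^{\pm1}$. There are then infinitely many such $\ell$.

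An \emph{allowable} base change is a solvable CM extension that preserves the image of $\rhobar$ and in which some such $\ell$ splits totally. It can be chosen with arbitrarily large completions at finitely many given places \cite[Lemma 4.1.2]{CHT}. It does not affect the modularity of a lift of an absolutely irreducible $\rhobar$ \cite[Proposition 6.5.13]{ACC}.

A two dimensional representation is \emph{large} if the Zariski closure of its image contains $\SL_2$. An absolutely irreducible one that is not large is induced or has finite projective image. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. A \emph{point} $x$ of the spectrum of a complete Noetherian local $\cO$-algebra with residue field $k$ means a prime of dimension one. Its residue field is a local field, usually called $K$. We fix a non-principal ultrafilter on the positive integers, and ``almost all $N$'' and limits over $N$ refer to it.

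\section{Deformation Theory}\label{s:def}

We first describe the local deformation rings. We then construct the patched Galois groups and bound their deformation spaces from below. Finally we bound the dihedral locus from above.

Let $F$ be a CM field of degree $2d$, and let $\rhobar:G_F\to\GL_2(k)$ be absolutely irreducible with all eigenvalues in $k$. Let $\nu:G_F\to\cO^\times$ lift $\det\rhobar$, and put $\psi=\nu\epsilon$. Let $S=S_p\sqcup R\sqcup S_0$ be a finite set of finite places, where $S_p$ consists of those above $p$. Put $n_v=[F_v:\Q_p]$ for $v\in S_p$, and $n_v=0$ otherwise. We assume:
\begin{enumerate}
\item[A1] $\rhobar$ is everywhere unramified and is trivial on $G_v$ for $v\in S_p\cup R$, and $\nu$ is unramified outside $p$;
\item[A2] for $v\in S_p$ we have $\zeta_p\in F_v$ and $n_v\ge2$, and $\psi$ is trivial on the roots of unity of $F_v$; for $v\in R$ we have $q_v\equiv1\pmod{p^2}$;
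\item[A3] $S_0$ generates the class group of $F$, and $|S_p|\ge3|R|+5$.
\end{enumerate}

\subsection{Local deformation rings}

\subsubsection{}
For $v\in S_p$, let $A_v$ classify the following pairs $(\rho,\chi_v)$. The lift $\rho$ of $\rhobar|_{G_v}$ has determinant $\nu$. The character $\chi_v$ is residually trivial and trivial on roots of unity. With $\chi_v'=\nu/\chi_v$,
\[\tr\rho=\chi_v+\chi'_v,\qquad(\rho(g)-\chi_v(g))(\rho(h)-\chi'_v(h))=0\quad(g,h\in G_v).\]
Put $\kappa_v=\chi_v/\chi'_v$. The condition $\kappa_v=\epsilon$ says that $\chi_v^2=\psi$, and is given by $n_v+1$ equations.

Let $\zeta$ be either $1$ or a fixed primitive $p^2$-th root of unity. For $v\in R$, let $A_v^\zeta$ classify the lifts, of arbitrary determinant, in which a fixed generator $\tau_v$ of tame inertia has characteristic polynomial $(X-\zeta)(X-\zeta^{-1})$. For $v\in S_0$, let $A_v$ classify the unramified lifts of determinant $\nu$. Let $A^\zeta$ be the completed tensor product of these rings. The ring $A^\zeta/\varpi$ does not depend on $\zeta$.

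For $C\subset R$, let $\cA_C\subset\Spec A^1$ be the locus where the lift at $v\in R$ is unramified if $v\notin C$, and is an extension of an unramified character $\gamma$ by $\gamma\epsilon$ if $v\in C$. These sets cover $\Spec A^1$. Put
\[a=1+4d+3|S|+|R|,\qquad \cW_C=\cA_C\cap\{\varpi=0,\ \kappa_v=1\text{ for all }v\in S_p\}.\]

\begin{lem}\label{local}
\begin{enumerate}
\item The sets $\cA_C$, and $\Spec A^\zeta$ for $\zeta\ne1$, are closed and irreducible of dimension $a$, with generic points of characteristic $0$. The special fibres of the $\cA_C$ are irreducible and distinct.
\item The inverse image of $\cA_C$ in the spectrum of the completed local ring at any of its primes is irreducible. For $\zeta\ne1$ the same holds for $\Spec A^\zeta$, at primes where the lifts at $R$ are trivial. Both statements remain true after adjoining a power series variable.
\item For $v\in S_p$, the set $\cA_C\cap\{\kappa_v=\epsilon\}$ has pure dimension $a-n_v$. The set $\cW_C$ is irreducible of dimension $a-1-2d$.
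\end{enumerate}
\end{lem}

\begin{proof}
Each space in (1) is the image of a projective $A^\zeta$-scheme $\cY$, obtained by adding a stable line at certain places. We describe the completed local rings of $\cY$ at closed points, one place at a time. In each case one variable moves the line.

For $v\in S_p$, add a line on which $G_v$ acts by $\chi_v$. The equations of $A_v$ show that there is one over any field. In an adapted basis $\rho=\chi_v'\left(\begin{smallmatrix}\kappa_v&b\\&1\end{smallmatrix}\right)$ with $b$ a cocycle. The maximal pro-$p$ quotient of $G_v$ has $n_v+2$ generators $\gamma_j$ and one relation. So the values $b(\gamma_j)$ are subject to a single equation
\begin{equation}\label{fox}
\textstyle\sum_jd_j\,b(\gamma_j)=0,
\end{equation}
where the $d_j$ lie in the ring $\cO[[\Z_p^{n_v+1}]]$ parametrizing $\chi_v$. Their common zero locus is the support of $H^2(G_v,\kappa_v)$, which is $\{\kappa_v=\epsilon\}$ by local duality. We get an $\cO$-flat hypersurface of relative dimension $2n_v+3$, formally smooth off this locus. The locus itself is a union of formally smooth pieces of relative dimension $n_v+3$, one for each possible $\chi_v$, all with the same special fibre.

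For $v\in C$, add the line carrying $\gamma\epsilon$. The result is formally smooth of relative dimension $4$. For $\zeta\ne1$ and $v\in R$, Frobenius commutes with $\tau_v$, and we add a stable line on which $\tau_v$ acts by $\zeta$. If $\tau_v$ and Frobenius act by $\left(\begin{smallmatrix}\zeta&x\\&\zeta^{-1}\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}\alpha&y\\&\beta\end{smallmatrix}\right)$, the only equation is $(\alpha-\beta)x=(\zeta-\zeta^{-1})y$.

Thus $\cY$ is an $\cO$-flat local complete intersection that is regular in codimension one, and so it is normal. For $\zeta=1$ the same is true of its special fibre. Over the primes allowed in (2), including the maximal ideal, the geometric fibres of $\cY$ are products of points and projective lines. Hence $\cY$ is connected, so irreducible, and for $\zeta=1$ so is its special fibre. By excellence $\cY$ stays normal over a completed local ring, and it is then proper with connected closed fibre. This gives (2). The lines are generically unique on each locus in the statement, which gives the dimensions. Finally, at the generic point of the special fibre of $\cA_C$, the ramified places of $R$ are exactly those in $C$.
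\end{proof}

\subsection{Global deformations}

\subsubsection{}\label{data}
Let $M=F(\rhobar,\zeta_p)$. Let $U$ be the group of $(S_p\cup S_0)$-units of $F$, and put $F_\infty=F(\mu_{p^\infty},U^{1/p^\infty})$. The projective image of $\rhobar$ is not an extension of a cyclic group by a $p$-group, and $F_\infty/F(\zeta_p)$ is a pro-$p$ extension. So we can fix $g_0\in G_{F_\infty}$ such that $\rhobar(g_0)$ has distinct eigenvalues $\alpha,\beta$.

A \emph{datum} $\bQ$ is a finite set of sequences $\bq=(q_N)_N$ of unramified degree one places outside $S$, distinct for each $N$, with chosen decomposition groups. We require that, for any finite subextension of $F_\infty/F$ and almost all $N$, the place $q_N$ splits totally in it and $\rhobar(\Frob_{q_N})=\rhobar(g_0)$. Write $Q_N=\{q_N:\bq\in\bQ\}$.

Let $G_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $M$ unramified outside $S\cup Q_N$. By class field theory these groups are quotients of one finitely generated free profinite group. Let $G=G_\bQ$ be the quotient by the limit of the kernels, taken in the compact space of closed subgroups. A finite quotient of the free group factors through $G$ exactly when it factors through almost all $G_N$. In particular $H^1(G,W)=H^1(G_N,W)$ for finite $W$ and almost all $N$.

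Every sequence of elements of the $G_N$ has a limit in $G$. So we have maps $G_v\to G$ for $v\in S$. For $\bq\in\bQ$ we have commuting elements $\sigma_\bq,\tau_\bq$, the limits of Frobenius elements and of generators of inertia. If $\bQ\subset\bQ'$, then $G_\bQ$ is the quotient of $G_{\bQ'}$ by the new $\tau_\bq$.

\subsubsection{}\label{spaces}
To introduce frames, let $\Pi$ be the free profinite product of $G$ with groups $f_v^{\Z_p}$, one for each place of $S$ but one. For the remaining place put $f_v=1$. We map $G_v$ to $\Pi$ by $g\mapsto f_vgf_v^{-1}$, and put $\rhobar(f_v)=1$ and $\nu(f_v)=1$.

Let $\widetilde X^\zeta$ be the spectrum of the ring classifying lifts $\rho$ of $\rhobar$ to $\Pi$, with characters $(\chi_v)_{v\in S_p}$, whose local restrictions are classified by $A^\zeta$. Let $X^\zeta\subset\widetilde X^\zeta$ be defined by $\det\rho=\nu$. It is formally smooth of relative dimension $3|S|$ over the corresponding unframed deformation space of $G$. Let $X_C\subset X^1$ and $\widetilde X_C\subset\widetilde X^1$ be the inverse images of $\cA_C$. The spaces for $\bQ$ are closed in those for any larger datum. A point $x$ is called large if $\rho_x|_G$ is.

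Let $\fT$ classify the residually trivial characters of $\Pi$ that are trivial at $S_p\cup S_0$ and unramified at $R$. For each $m$, the elements of $U$ are $p^m$-th powers at $Q_N$ for almost all $N$. By A3 and class field theory, $\fT$ is therefore a formal torus of dimension $|\bQ|+|S|-1$. The twisting map
\begin{equation}\label{twist}
X^\zeta\times\fT\longrightarrow\widetilde X^\zeta
\end{equation}
is finite, since its closed fibre is that of $\fT[2]$. Put
\[D=1+d+|\bQ|+3|S|,\qquad\widetilde D=D+|\bQ|+|S|-1.\]

\begin{prop}\label{lower}
Let $\cW\subset\Spec A^1$ be closed and irreducible, let $X_\cW$ be its inverse image in $X^1$, and put $\delta=\dim\cW+D-a$.
\begin{enumerate}
\item The components of $X_\cW$ have dimension $\ge\delta-3$. Any two are joined by a chain of components whose consecutive intersections have dimension $\ge\delta-4$.
\item A component through a large point $x$ of characteristic $0$ has dimension $\ge\delta$.
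\end{enumerate}
\end{prop}

\begin{proof}
Choose finite places $w_N\notin S\cup Q_N$, and define $X^+$ as we defined $X^1$, but allowing ramification at $w_N$. At finite level, the map
\[H^2(G_{F,S\cup Q_N\cup\{w_N\}},\ad^0\rhobar)\longrightarrow\textstyle\bigoplus_{v\in S\cup Q_N}H^2(G_v,\ad^0\rhobar)\]
is onto by Poitou--Tate duality, because $w_N$ is omitted on the right. Consider the global ring of determinant $\nu$ with $\SL_2$-frames at $S\cup Q_N$. The usual obstruction theory and the Euler characteristic formulas \cite[\S4.1]{Kis} present it over the local rings with a bounded number $g$ of variables and $g+3d$ relations. The local ring at $q\in Q_N$ is $\cO[[x_1,x_2,x_3,s]]/((1+s)^{p^e}-1)$, and its relation tends to $0$ with $N$. Three equations remove the frame at $q$, and $|R|$ equations fix the determinants in $A^1$. The remaining relations have limits, since they lie in a fixed compact ring. So the ring of $X^+$ is
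\[A^1[[z_1,\dots,z_{g'}]]/(h_1,\dots,h_r),\qquad g'-r=|\bQ|-3d-|R|=D-a.\]
Three more equations, saying that the limit $\tau$ of generators of inertia at $w_N$ acts trivially, cut out $X^1$. Part (1) now follows from Krull's theorem and Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}.

For (2), largeness provides $\sigma\in G$ such that $\epsilon(\sigma)^{\pm1}$ is not an eigenvalue of $\sigma$ on $\ad\rho_x$. Choose the $w_N$ with Frobenius elements tending to $\sigma$. In a deformation of $\rho_x$ to an Artinian $K$-algebra, the relation $\sigma\tau\sigma^{-1}=\tau^{\epsilon(\sigma)}$ forces $\tau$ to act trivially, by induction on the length. So $X^+=X^1$ near $x$.
\end{proof}

\subsection{Deformations of dihedral representations}

\subsubsection{}\label{small}
For a $\Pi$-module $W$, let $Z_S(W)$ be the space of continuous cocycles $\Pi\to W$ that vanish identically on $G_v$ for all $v\in S$.

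Let $L$ be one of the finitely many quadratic fields from which $\rhobar$ is induced, say $\rhobar=\Ind\thetabar$. Let $\eta$ be its quadratic character, with $\eta(f_v)=1$, and write $G_L$ for the kernel of $\eta$ on $G$. The places of $S_p\cup R$ split in $L$. Let $\cD_L\subset X^1$ be the closed set on which $\tr\rho$ vanishes on $G\smallsetminus G_L$. On it $\rho|_G=\Ind\theta$ for a unique lift $\theta$ of $\thetabar$. For $V\subset S_p\cup R$, let $\cD_L(V)$ be the locus in the special fibre of $\cD_L$ on which $\rho$ is trivial at $V$.

A point outside all the $\cD_L$ is large unless its projective image is finite. In characteristic $p$ the latter forces all traces to lie in $k$. The point then lies in the fibre over the closed point of the unframed space, which has dimension $3|S|$.

\begin{lem}\label{dihedral}
Put $m_V=3|S|+2d+\dim Z_S(\Q_p(\eta))-\sum_{v\in V}(n_v+1)$.
\begin{enumerate}
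\item $\dim\cD_L(V)\le m_V$.
\item Let $v\in S_p$, and let $Z\subset\cD_L\cap\{\kappa_v=\epsilon\}$ be closed and irreducible of dimension $m_{\{v\}}+1$. Then $Z$ is stable under changes of frame. It is also stable under multiplying $\theta$ by $\exp(ut)$, for $t\in Z_S(K(\eta))$ and small $u\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dim Z^1(\Pi,\Q_p(\eta))=h^1(G,\Q_p(\eta))+|S|$ and $\dim Z^1(G_v,\Q_p(\eta))=n_v+1$. So the classes in $H^1(G,\Q_p(\eta))$ trivial at $V$ form a space of dimension at most $m_V-3|S|$. This is the dimension of the diagonalizable group of characters $\lambda$ of $G_L$ such that $\lambda$ is trivial on the image of the transfer from $G$, and $\lambda^2$ is trivial above $V$. The ratio of two possible $\theta$ is such a $\lambda$. Moreover each $\chi_{v'}$ is the restriction of $\theta$ at one of the two places above $v'$. This proves (1).

In (2) these choices of places are constant on $Z$. So $Z$ embeds in the space of frames over a torsor under the group above. By its dimension, $Z$ is a whole component of that space. Hence it is stable under the maximal torus of the group, which contains $\exp(ut)$.
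\end{proof}

\section{Modular forms}\label{s:mod}

In this section we patch the nearly ordinary cohomology of $\GL_2$ with central character $\psi$. The levels are not neat, so the resulting complex may be unbounded, but we show that it is bounded at large points. A vanishing theorem of this kind was first proved in \cite{AKT}. We assume in addition:
\begin{enumerate}
\item[A4] $\rhobar$ is decomposed generic, $d>1$, $R$ is stable under complex conjugation, and every prime that ramifies in $F$ or lies below $S_p\cup R$ splits in an imaginary quadratic subfield of $F$;
\item[A5] some place of $R$ lies above a prime $\ge5$ that is unramified in $F$.
\end{enumerate}

\subsection{Nearly ordinary complexes}

\subsubsection{}\label{complexes}
Let $\cS$ be the completed group ring over $\cO$ of $\prod_{v|p}(\cO_{F_v}^\times/\text{torsion})\times\Z_p^\bQ$. It is regular of dimension $1+2d+|\bQ|$. The deformation rings are $\cS$-algebras through the $\chi_v$, and through the action of $\tau_\bq$ on the eigenline of $\sigma_\bq$ that lifts $\alpha$.

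Let $K_0\subset\GL_2(\A_F^\infty)$ consist of the integral matrices that are upper triangular modulo $v^c$ for $v\in S_p$, and modulo $v$ for $v\in R\cup Q_N$. Let $K_1$ be the subgroup on which they are unipotent. It is neat by A5. Let $J\subset\cS$ be an open ideal. For large $c$ and almost all $N$, define $\xi:K_0\A_F^{\infty,\times}\to(\cS/J)^\times$ to be $\psi$ on the centre, trivial on $K_1$, and $[y]\,\omega(y)$ on $\mathrm{diag}(y,1)$. Here $[y]$ is the tautological character at $S_p\cup Q_N$, and $\omega$ is the tame character at $R$ sending each $\tau_v$ to $\zeta$.

Let $\cF_J$ be the space of functions $f:\GL_2(\A_F^\infty)\to(\cS/J)^\vee$ with $f(g\kappa)=\xi(\kappa)f(g)$. The group $\PGL_2(F)$ acts on it. The Pontryagin dual of $R\Gamma(\PGL_2(F),\cF_J)$ is a finite sum of chain complexes of arithmetic groups with coefficients in characters. So it is a complex of finite free $\cS/J$-modules in homological degrees $\ge0$.

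Our Hecke algebra is generated by the centre, the $T_w$ for $w$ outside $S_p\cup R\cup Q_N\cup Q_N^c$, and the operators $t_v(y)$ given by $\mathrm{diag}(y,1)$, for $v\in S_p\cup R\cup Q_N$ and $0\neq y\in\cO_{F_v}$. Let $\fm$ be its maximal ideal attached to $\rhobar$ for which $U_v=t_v(\varpi_v)$ is congruent to $1$ at $S_p\cup R$ and to $\alpha$ at $Q_N$. Let $\bC^\zeta_N(J)$ be the summand of the dual complex at $\fm$. It is compatible with change of $J$, and does not depend on $c$ by Hida's lemma \cite{Hid}, \cite[\S5.2]{ACC}.

\begin{lem}\label{oldforms}
If $\Z_p^\bQ$ acts trivially on $\cS/J$, then $\bC^\zeta_N(J)$ is Hecke equivariantly isomorphic to the complex for $\bQ=\emptyset$.
\end{lem}

\begin{proof}
The argument is standard, and we check that it allows $p=2$. By Nakayama's lemma we may take $\cS/J=k$, and we add one place $q$ at a time. Let $i$ and $\tr$ be the pullback and trace between spherical and Iwahori level, and let $e$ project to the generalized $\alpha$-eigenspace of $U_q$. The Iwahori Hecke algebra is $k[\Z^2\rtimes\{1,w\}]$. Here $i\circ\tr=1+w$, and $w$ exchanges the eigenspaces for $\alpha$ and $\beta$. So $e\circ i\circ\tr$ is the identity on the image of $e$. At spherical level, let $\tilde\alpha,\tilde\beta$ be the roots of the Hecke polynomial lifting $\alpha,\beta$. Then $\tr\circ e\circ i=(T_q-2\tilde\beta)/(\tilde\alpha-\tilde\beta)=1$.
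\end{proof}

\subsection{Modular Galois representations}

Let $X_{K_1}$ be the locally symmetric space for $\GL_2$ of level $K_1$. The following combines \cite[Theorems 3.1.1 and 5.5.1]{ACC}, as in \S6.6 there.

\begin{thm}\label{lgc}
Let $\mathbf T$ be the image of the Hecke algebra in the endomorphisms of $R\Gamma(X_{K_1},\cO)_\fm$. There is an ideal $\mathfrak n$, nilpotent of an exponent depending only on $[F:\Q]$, and a lift $\rho:G_F\to\GL_2(\mathbf T/\mathfrak n)$ of $\rhobar$ with these properties.
\begin{enumerate}
\item It is unramified outside $S_p\cup R\cup Q_N$, we have $\tr\rho(\Frob_w)=T_w$, and $\epsilon\det\rho$ gives the action of the centre.
\item For $v\in S_p\cup R\cup Q_N$ we have $\tr\rho=t_v+t_v'$ on $G_v$, where $t'_v=\det\rho/t_v$.
\item For $v\in S_p$ and $g,h\in G_v$ we have $(\rho(g)-t_v(g))(\rho(h)-t'_v(h))=0$.
\end{enumerate}
\end{thm}

\begin{lem}\label{descent}
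\begin{enumerate}
\item The conclusion of \ref{lgc} holds for the Hecke algebra of $H_i(\bC^\zeta_N(J))$, with an exponent depending only on $i$ and $F$.
\item There are quadratic extensions $L_1,\dots,L_s$ of $F$, independent of $N$ and $J$ and cut out by $G_\emptyset$, such that $T_{w_1}\cdots T_{w_s}$ kills $H_i(\bC_N^\zeta(J))$ whenever $i>3d$, the $w_j$ are distinct, and $w_j$ is inert in $L_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak b$ be the annihilator of $R\Gamma(X_{K_1},\cO)_\fm$. The Hochschild--Serre spectral sequence for $K_1\subset K_0\A_F^{\infty,\times}$ shows that $\mathfrak b^{i+1}$ kills $H^i(\GL_2(F),\cF_J)_\fm$. The complex $R\Gamma(\GL_2(F),\cF_J)$ has a filtration with graded pieces
\[R\Hom\big(H_j(F^\times,\Z),R\Gamma(\PGL_2(F),\cF_J)\big)[-j],\qquad j\ge0.\]
So the kernel of $H^i(\PGL_2(F),\cF_J)\to H^i(\GL_2(F),\cF_J)$ is filtered by boundedly many subquotients of groups $\mathrm{Ext}^e(H_j(F^\times,\Z),H^{i'}(\PGL_2(F),\cF_J))$ with $i'\le i-2$. By induction on $i$, a bounded power of $\mathfrak b$ kills $H^i(\PGL_2(F),\cF_J)_\fm$. This proves (1).

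The boundary cohomology of $X_{K_1}$ vanishes at $\fm$ \cite[Theorem 4.2]{NT}. The same argument therefore gives $H^*(B(F),\cF_J)_\fm=0$ for the Borel subgroup $B\subset\PGL_2$, also when Iwahori level is added at further places.

Let $\Gamma\subset\PGL_2(F)$ be one of our arithmetic groups. By A5 its finite subgroups embed in the multiplicative group of a residue field, so they are cyclic. An element $\gamma\in\Gamma$ of order $p$ generates a quadratic \'etale algebra. If this is a field, it is $F(\zeta_p)$ for odd $p$. For $p=2$ it is unramified outside $2$, since $\det\gamma$ has even valuations. Let $L_1,\dots,L_s$ be the finitely many possible fields.

The operator $\prod T_{w_j}$ factors through the cohomology with Iwahori level at the $w_j$. At that level the eigenvalues of $\gamma$ lie in each $F_{w_j}$, so the algebra is split. The normalizer of $\langle\gamma\rangle$ in $\Gamma$ then lies in the split torus containing $\gamma$, since otherwise $\Gamma$ would contain a non-cyclic dihedral group. For $i>3d$, restriction from $\Gamma$ to these normalizers is injective on $H^i$ \cite[X, Corollary 7.4]{Bro}. Hence restriction to $B(F)$ is injective, and the $\fm$-part of $H^i$ vanishes at that level.
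\end{proof}

\subsection{Patching}

\subsubsection{}
By \ref{oldforms}, the terms of the minimal models of the $\bC_N^\zeta(J)$ have ranks independent of $N$ and $J$. Taking the limit over $N$, and then the inverse limit over $J$, gives a complex $\bC^\zeta$ of finite free $\cS$-modules in degrees $\ge0$.

By Carayol's lemma the unframed deformation rings are generated over $\cS$ by the $\chi_v(\varpi_v)$ and the traces of finitely many elements of $G$. The same elements serve for both values of $\zeta$. Write them as limits of Frobenius elements. In this way a power series ring $P$ over $\cS$ maps onto both rings, and acts up to homotopy on both complexes through the corresponding operators $U_v$ and $T_w$. There is a $P$-equivariant isomorphism $\bC^1/\varpi\cong\bC^\zeta/\varpi$. We pull back supports and cycles from the unframed space to $X^\zeta$ without comment.

\begin{prop}\label{patched}
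\begin{enumerate}
\item The finite $P$-module $H_i(\bC^\zeta)$ is supported on $X^\zeta$. For $i>3d$ its support contains no large point.
\item Twisting by an element of $\fT[2](\cO)$ lifts to a semilinear automorphism of $H_i(\bC^\zeta)$.
\item Let $\pi$ be cuspidal, regular algebraic and $\iota$-ordinary, with $r_\iota(\pi)$ lifting $\rhobar$. Suppose it has Iwahori fixed vectors at $R$ and is unramified outside $S_p\cup R$. Let $\mu$ be a residually trivial character, unramified outside $p$, with $\det(r_\iota(\pi)\otimes\mu)=\nu$. Suppose that $\mu$ and the ordinary characters $t_v$ of $\pi$ are trivial on the roots of unity at $S_p$. Then $r_\iota(\pi)\otimes\mu$ gives a point $x_\pi$ of the support of $H_*(\bC^1)$. The fibre of $\bC^1$ at the prime of $\cS$ below $x_\pi$ has homology only in degrees $[d,2d]$.
\item Suppose a nearly ordinary representation $\rho$ of $G_F$, with its characters $\chi_v$, gives a point of the support of $H_*(\bC^1)$. Then $\rho$ is modular, by an $\iota$-ordinary $\pi$ of the weight of $\rho$.
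\end{enumerate}
\end{prop}

\begin{proof}
Fix $i$. For each $J$, the limit over $N$ of the lifts in \ref{descent}(1) is a deformation of $G$ satisfying the conditions that define $X^\zeta$, compatibly with $P$. So a power of the ideal of the deformation space, independent of $J$, kills $H_i(\bC^\zeta/J)$. It then kills $H_i(\bC^\zeta)$. In the same way, for $i>3d$, \ref{descent}(2) shows that $\prod_j\tr\rho(\sigma_j)$ vanishes on the support whenever each $\sigma_j\in G$ is non-trivial on $L_j$. At a large point the $\sigma_j$ can be chosen with non-zero traces. This proves (1).

An element of $\fT[2](\cO)$ is, on $G$, a limit of quadratic characters $\lambda_N$ unramified outside $Q_N$. Multiplying functions by $\lambda_N\circ\det$ gives (2).

Multiplying by $\mu\circ\det$ reduces (3) to the case $\mu=1$. In (3) and (4) we then consider a prime of $\cS$ of regular algebraic weight that is trivial on $\Z_p^\bQ$. By \ref{oldforms} and independence of weight \cite{Hid}, \cite[\S5.2]{ACC}, the fibre of $\bC^1$ there computes the $\fm$-part of the cohomology at a fixed level, with an algebraic coefficient system in characteristic $0$. Since $\rhobar$ is irreducible, this cohomology is cuspidal and lies in degrees $[d,2d]$ \cite{Har}. Its eigensystems are those of the $\iota$-ordinary cuspidal representations of this weight, level and central character that lift $\rhobar$. By Nakayama's lemma, a point above this prime lies in the support of $H_*(\bC^1)$ exactly when it occurs in the fibre. Both statements follow.
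\end{proof}

\section{Galois Cohomology and Auxiliary Primes}\label{s:aux}

We show that dual Selmer groups can be shrunk by enlarging the datum. We do this for the adjoint representation at a large point, and for two modules attached to a dihedral point.

\subsection{Dual Selmer groups}

\subsubsection{}
Let $W$ be a finite dimensional representation of $\Pi$ over a local field $K$ of residue characteristic $p$. Let $H^\perp(W)\subset H^1(G,W^*(1))$ consist of the classes that are trivial on each $\langle\sigma_\bq,\tau_\bq\rangle$. Then
\begin{equation}\label{gw}
\dim Z_S(W)=\dim H^\perp(W)-h^0(G,W^*(1))-d\dim W+\sum_{\bq\in\bQ}\dim W_{\langle\sigma_\bq,\tau_\bq\rangle}.
\end{equation}
Indeed, for finite $W$, with lengths in place of dimensions, this is the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT} for almost all $G_N$. One takes the zero condition at $S$ and no condition at $Q_N$, and the frames account for the terms $H^0(G_v,W)$ and $H^0(G,W)$. Apply it to a stable lattice modulo the $m$-th power of a uniformizer. Each term is computed from kernels of fixed systems of linear equations in finitely many unknowns, since our groups are finitely generated. Its length is therefore $m$ times the corresponding dimension, plus $O(1)$.

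Let $H\subset G$ be the subgroup fixing $MF_\infty$, and let $\sigma_0\in G$ act on $MF_\infty$ as $g_0$ does. Call $c\in H^1(G,W^*(1))$ \emph{invisible} if $c(\sigma)\in(\sigma-1)W^*(1)$ for all $\sigma\in\sigma_0H$.

\begin{lem}\label{cheb}
The space $H^\perp(W)$ can only shrink when $\bQ$ is enlarged, and for a suitable enlargement it consists of invisible classes.
\end{lem}

\begin{proof}
A class trivial on a new $\tau_\bq$ is inflated from $G_\bQ$. Let $\sigma\in\sigma_0H$ be the limit of $\sigma_N\in G_N$. By Chebotarev's theorem, choose $q_N$ whose Frobenius agrees with $\sigma_N$ in all quotients of $G_N$ of order at most $N$. Adding $(q_N)$ to $\bQ$ gives a datum, and removes the classes with $c(\sigma)\notin(\sigma-1)W^*(1)$. We conclude by induction on the dimension.
\end{proof}

\subsection{Large points}

Call a large point $x$ \emph{good} if $H^\perp(\ad\rho_x)$ lies in the image of $H^1(G/H,K(1))$, where $K$ is embedded as the scalars. A good point stays good when $\bQ$ is enlarged.

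\begin{lem}\label{good}
A large point becomes good after enlarging $\bQ$. At a good point, $\dim Z_S(\ad\rho_x)\le\widetilde D-a$.
\end{lem}

\begin{proof}
Since $G/H$ is virtually solvable, $\rho_x|_H$ is absolutely irreducible. Let $c$ be invisible. On the closed group generated by $\sigma_0$ and $H$ the character $\epsilon$ is trivial, so $\tilde\rho=(1+uc)\rho_x$ is a representation over $K'=K[u]/(u^2)$. It has the same trace as $\rho_x$ on $\sigma_0H$. Both representations map $K'[H]$ onto $M_2(K')$. The kernel of each is the largest two-sided ideal killed by the linear form $h\mapsto\tr\rho_x(\sigma_0h)$. So they differ by an automorphism of $M_2(K')$, which is inner. Thus $c|_H$ is a coboundary, and \ref{cheb} gives the first claim.

The field $MF_\infty$ is unramified outside $S_p\cup S_0$. By Kummer theory and A3,
\[h^1(G/H,K(1))\le\dim_K(U\otimes K)=|S|-|R|+d-1+h^0(G,K(1)).\]
Now \eqref{gw} gives $\dim Z_S(\ad\rho_x)\le|S|-|R|-1-3d+2|\bQ|=\widetilde D-a$.
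\end{proof}

\subsection{Dihedral points}

\subsubsection{}\label{restrict}
Let $z\in\cD_L$ be a point of characteristic $0$ with infinite projective image and with all $\rho_z(f_v)=1$. In a basis in which $\rho_z(G_L)$ is diagonal, $\ad^0\rho_z=\ft\oplus\fs$. Here $\ft=K(\eta)$ is the diagonal part and $\fs$ is the antidiagonal part. Let $H'\subset H$ be the kernel of the action on $\fs$.

For $W=\ft(1)$, $\fs$ or $\fs(1)$, restriction from $G$ to $H'$ is injective on $H^1(G,W)$. To see this, let $\Delta$ be the kernel of $\rhobar$, $\epsilon$ and $\fs$ on $G/H'$. By Kummer theory $\Delta$ embeds equivariantly in a power of $\Z_p(1)$. As $W$ is irreducible and is not $K(1)$, we have $\Hom_G(\Delta,W)=0$. The quotient by $\Delta$ has an open abelian subgroup acting on $W$ through non-trivial characters, so its $H^1$ vanishes too. The same argument, which then needs no point $z$, shows that restriction to $H$ is injective on $H^1(G,\Q_p(\eta)(1))$.

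\subsubsection{}\label{ample}
Suppose $g_0\in G_L$. An invisible class in $H^1(G,\Q_p(\eta)(1))$ vanishes on $\sigma_0H$, hence on $H$, and so is zero. By \ref{cheb} and \eqref{gw}, $\dim Z_S(\Q_p(\eta))=|\bQ|-d$ once $\bQ$ is suitably enlarged. If $g_0\notin G_L$, then \eqref{gw} shows that this dimension stays bounded as $\bQ$ grows.

Call $\bQ$ \emph{ample} if $|\bQ|\ge d+|S_p|$ and, for every $L$, we have $\dim Z_S(\Q_p(\eta))\le|\bQ|-d$, with equality exactly when $g_0\in G_L$. Ample data exist and stay ample when enlarged. For ample $\bQ$, \ref{dihedral} gives
\begin{equation}\label{dimD}
\dim\cD_L(V)\le m_V\le D-1-\sum_{v\in V}(n_v+1),
\end{equation}
and the second inequality is strict unless $g_0\in G_L$.

\begin{lem}\label{heis}
Let $z$ be as in \ref{restrict}, with $g_0\in G_L$. Let $\phi:\Pi\to\fs$ be a cocycle whose restriction to $G$ is not a coboundary. Let $\fe=\fs\oplus\ft$, with the action
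\[g(s,t)=(gs+[\phi(g),gt],\,gt).\]
After enlarging $\bQ$, we have $\dim Z_S(\fe)\le|\bQ|-3d$.
\end{lem}

\begin{proof}
The coinvariants of $\fe$ under each $\sigma_\bq$ have dimension one. So by \ref{cheb} and \eqref{gw}, it suffices to show that an invisible class is zero. The trace form identifies $\fe^*$ with $\ft\oplus\fs$, with the action $g(t,s)=(gt+[\phi(g),gs],gs)$. Any $\sigma\in\sigma_0H$ fixes $\ft(1)$, and $\sigma-1$ is invertible on $\fs(1)$. So $(\sigma-1)\fe^*(1)$ meets $\ft(1)$ trivially.

Let $c=(c_\ft,c_\fs)$ be an invisible cocycle. If $c_\fs$ is a coboundary, we may assume it is zero. Then $c_\ft$ vanishes on $\sigma_0H$, and its class is zero by \ref{restrict}.

Otherwise $\phi$ and $c_\fs$ restrict to non-zero equivariant homomorphisms on $H'$. The modules $\fs$ and $\fs(1)$ are irreducible and not isomorphic, so $(\phi,c_\fs)(H')$ spans $\fs\oplus\fs(1)$. Hence there are $h_1,h_2\in H'$ with
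\[[\phi(h_1),c_\fs(h_2)]-[\phi(h_2),c_\fs(h_1)]\ne0.\]
This element of $\ft(1)$ is $c(h)$, where $h=h_1h_2h_1^{-1}h_2^{-1}$. Now $h$ acts trivially on $\fe^*(1)$, and $c(h\sigma_0)-c(\sigma_0)=c(h)$. So $c(h\sigma_0)$ and $c(\sigma_0)$ cannot both lie in $(\sigma_0-1)\fe^*(1)$, a contradiction.
\end{proof}

\section{Promodularity}\label{s:pro}

Here we prove the lifting theorem. We first show that components cannot branch at good points. We then show that the components through any two large points of characteristic $0$ meet, once the datum is large enough. Ihara avoidance at the meeting point completes the proof. All data in this section are ample.

\subsection{Components through good points}

\subsubsection{}\label{embed}
Let $x$ be a good point of $\widetilde X^\zeta$. Choose an unramified extension $\cO'$ of $\cO$ with the same residue field as $K$. Extend scalars to $\cO'[[T]]$, and lift $x$ by sending $T$ to a uniformizer of $K$. Then $x$ and its image in the local space have the same residue field, and the relative tangent space is $Z_S(\ad\rho_x)$. By \ref{good}, the completed local ring at $x$ is a quotient of
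\[B^\zeta=\widehat A^\zeta[[z_1,\dots,z_{\widetilde D-a}]],\]
where $\widehat A^\zeta$ is the completion of $A^\zeta\otimes_\cO\cO'[[T]]$ at the image of $x$. The ring $B^\zeta$ has dimension $\widetilde D$. An irreducible closed set through $x$ keeps its dimension under this flat base change. By \ref{local} we obtain the following.

\begin{lem}\label{unique}
At a good point $x$, the components of $\widetilde X^\zeta$ have dimension $\le\widetilde D$, and those of its special fibre have dimension $<\widetilde D$. If $\widetilde X_C$ has a component of dimension $\widetilde D$ through $x$, it has no other component through $x$.\qed
\end{lem}

\subsubsection{}\label{Y}
Let $x\in X_C$ be a good point of characteristic $0$, and let $Y_1$ be a component of $X_C$ through it. By \ref{lower}, $\dim Y_1\ge D$. So the image $\widetilde Y$ of $Y_1\times\fT$ under \eqref{twist} is the unique component of $\widetilde X_C$ through $x$, and $\dim Y_1=D$. Put
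\[Y=Y(x,C)=\widetilde Y\cap X^1.\]
This is the union of the twists of $Y_1$ by $\fT[2](\cO)$, so it has pure dimension $D$. By \ref{unique}, $Y$ grows with $\bQ$, and it contains every irreducible closed subset of $X_C$ that meets it in a good point.

\subsection{Crossing the dihedral locus}

Fix $v_1\in S_p$, and write $n_1=n_{v_1}$ and $\kappa=\kappa_{v_1}$. The next proposition improves on Krull's bound by one, which is just enough to leave the dihedral locus.

\begin{prop}\label{cross}
After enlarging $\bQ$, the set $Y\cap\{\varpi=0,\ \kappa=1\}$ has dimension $\ge D-n_1-1$.
\end{prop}

\begin{proof}
Suppose that this fails for every enlargement.

\emph{Step 1: the set $Y\cap\{\kappa=\epsilon\}$ is dihedral.} Let $Z$ be a component of it. By Krull's theorem and our supposition, $Z$ has dimension exactly $D-n_1-1$ and its generic point has characteristic $0$. If $Z$ lay in no $\cD_L$, it would contain a large point $y$ of characteristic $0$, because $\kappa=\epsilon$ has infinite order. Enlarge $\bQ$ to make $y$ good. Then $Y$ contains the components of $X_C\cap\{\kappa=\epsilon\}$ through $y$. These have dimension $\ge D-n_1$ by \ref{local}(3) and \ref{lower}(2), contrary to the supposition.

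So $Z\subset\cD_L$ for some $L$. Its special fibre lies in $\cD_L(\{v_1\})$. By \eqref{dimD}, $g_0\in G_L$ and \ref{dihedral}(2) applies to $Z$.

For $v\in R$, let $\kappa_v$ be the ratio of the two characters of $G_v$ on $\cD_L$, in either order. Call a point $z$ of such a component $Z$ \emph{general} if it has characteristic $0$, all $\rho_z(f_v)=1$, and $\kappa_v\notin\{1,\epsilon^{\pm1}\}$ at $z$ for all $v\in S_p\cup R$ other than $v_1$. General points exist, by \eqref{dimD} for the sets $\{v_1,v\}$.

\emph{Step 2: a Selmer group vanishes at some general point.} For general $z$, define subspaces $\cL_v\subset Z^1(G_v,\fs)$ containing the coboundaries. For $v\nmid p$ take the unramified cocycles; for $v\in R$ these are all the cocycles. For $v|p$ we have $\fs=K(\kappa_v)\oplus K(\kappa_v^{-1})$, and we take
\[\cL_v=Z^1(G_v,K(\kappa_v))\oplus B^1(G_v,K(\kappa_v^{-1})),\]
except that at $v_1$ we replace the first summand by a hyperplane containing the coboundaries. In every case $\dim\cL_v=n_v+2$. Let $Z_\cL(\fs)$ be the space of cocycles of $\Pi$ whose local restrictions lie in the $\cL_v$. It contains the $2|S|$-dimensional space of cocycles that are coboundaries on $G$.

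Choose $\bQ$, $z$ and the hyperplane so as to minimize $\dim Z_\cL(\fs)$. We claim that the minimum is $2|S|$. If not, take $\phi\in Z_\cL(\fs)$ that is not a coboundary on $G$, and enlarge $\bQ$ as in \ref{heis}. The point $z$ is still general. The space $Z_\cL(\fs)$ is unchanged, since the value of a cocycle at a new $\tau_\bq$ is fixed by $\sigma_\bq$ and hence zero.

Let $t\in Z_S(\ft)$. For small $u$, the representation $g\mapsto\exp(ut(g))\rho_z(g)$ is a general point by \ref{dihedral}(2), and has the same local restrictions as $\rho_z$. Its space $Z_\cL$ is the kernel of a matrix that is analytic in $u$. By minimality the rank of this matrix does not drop at $u=0$. So $\phi$ extends to a solution $\phi+u\phi_1$ modulo $u^2$. That is, the local restrictions of $\phi_1$ lie in the $\cL_v$, and
\[\phi_1(gh)=\phi_1(g)+g\phi_1(h)+[t(g),g\phi(h)].\]
Expanding $[\phi(gh),t(gh)]$ shows that $g\mapsto(\phi_1(g)+[\phi(g),t(g)],\,t(g))$ is a cocycle with values in $\fe$. Its local restrictions lie in $\cL_v\oplus0$.

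Thus the space of cocycles $\Pi\to\fe$ with local restrictions in $\cL_v\oplus0$ maps onto $Z_S(\ft)$, with kernel $Z_\cL(\fs)$. Therefore
\[(|\bQ|-d)+\dim Z_\cL(\fs)\le\dim Z_S(\fe)+\sum_{v\in S}\dim\cL_v\le(|\bQ|-3d)+(2d+2|S|).\]
This gives $\dim Z_\cL(\fs)\le2|S|$, and proves the claim. So every cocycle of $G$ satisfying the conditions $\cL_v$ is a coboundary.

\emph{Step 3: one equation is redundant at $z$.} Let $B$ be the local ring at $z$ of a component of $Y$. It is a domain, with maximal ideal $\fm_z$. Over $B$, take a basis that diagonalizes $\rho(\sigma_0)$. For $g\in G$, let $\rho^-(g)$ be the antidiagonal part of $\rho(g)$ if $g\in G_L$, and its diagonal part otherwise. Let $I\subset\fm_z$ be generated by the entries of all the $\rho^-(g)$. Then $I\ne0$, because the component contains a twist of the large point $x$.

A linear form $\lambda$ on $I/\fm_zI$ gives a cocycle
\[\phi_\lambda(g)=\lambda(\rho^-(g))\rho_z(g)^{-1}\in\fs.\]
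It vanishes at $\sigma_0$, and $\sigma_0-1$ is invertible on $\fs$. So it is a coboundary only if $\lambda=0$.

For $v|p$ we have $\chi_v\ne\chi'_v$ at $z$. So the equations of $A_v$ provide a free direct summand of $B^2$ of rank one on which $G_v$ acts by $\chi_v$. After ordering the basis, it is spanned by $e_1+u_ve_2$ with $u_v\in\fm_z$. In fact $u_v\in I$, because $\rho|_{G_v}$ is diagonal modulo $I$. It follows that the lower left entry of $\phi_\lambda|_{G_v}$ is a coboundary. So $\phi_\lambda$ satisfies all the conditions $\cL_v$, except possibly the hyperplane condition.

By Step 2, $I/\fm_zI$ is one dimensional, say $I=(y)$, and $\phi_\lambda$ violates the hyperplane condition for $\lambda\ne0$. Let $b$ be the cocycle of \eqref{fox} at $v_1$, in the basis $e_1+u_{v_1}e_2$, $e_2$. It takes values in $I$, and the reduction of $b/y$ at $z$ is not a coboundary. Applying \eqref{fox} to $b$ and to the coboundary $\kappa-1$, and cancelling $y$, we get
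\[\sum_jd_j\,\frac{b(\gamma_j)}y=0,\qquad\sum_jd_j\,(\kappa(\gamma_j)-1)=0.\]
The two coefficient vectors are linearly independent modulo $\fm_z$. So the ideal generated by the $n_1+2$ elements $d_j$ is generated by $n_1$ of them. It defines $\{\kappa=\epsilon\}$, so $Y\cap\{\kappa=\epsilon\}$ has dimension $\ge D-n_1$. This contradicts Step 1.
\end{proof}

\begin{prop}\label{meet}
Suppose given finitely many pairs $(x,C)$, with $x\in X_C$ large of characteristic $0$. After enlarging $\bQ$, these points are good, and the sets $Y(x,C)$ have a common good point $y_0$ of characteristic $p$ at which the lifts at $R$ are trivial.
\end{prop}

\begin{proof}
Let $\Omega_C\subset X_C$ be the inverse image of $\cW_C$, and put $m=D-2d-|S_p|$. The set $\Omega_C\cap\cD_L$ lies in $\cD_L(S_p)$, so has dimension $<m$ by \eqref{dimD}. Also $3|S|<m$. By \ref{small}, every closed subset of $\Omega_C$ of dimension $\ge m$ contains a large point.

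Start from the set in \ref{cross}, and impose $\kappa_v=1$ at the other $v\in S_p$, at a cost of $n_v+1$ equations each. We find $\dim(Y\cap\Omega_C)\ge m$. So, after enlarging $\bQ$, each $Y(x,C)\cap\Omega_C$ contains a large point.

By \ref{lower}(1), $\dim\Omega_\emptyset\ge D-2d-4$. Triviality at $R$ imposes $3|R|$ equations on $\Omega_\emptyset$. By A3 the resulting set contains a large point $y_0$, and this point lies in every $\Omega_C$. Again by \ref{lower}(1), the components of $\Omega_C$ are chained together along intersections of dimension $\ge D-2d-5\ge m$. So $Y(x,C)$ is joined to $y_0$ by finitely many irreducible closed subsets of $X_C$, with consecutive ones meeting in large points. Enlarge $\bQ$ to make all these points and $y_0$ good. By \ref{Y}, $Y(x,C)$ then contains the whole chain.
\end{proof}

\subsection{A modularity lifting theorem}

\begin{thm}\label{lifting}
Let $F$ be a CM field and $p$ a prime. Let $\rho:G_F\to\GL_2(\Qbar_p)$ be continuous, unramified at almost all places, nearly ordinary and large, with $\rhobar$ absolutely irreducible and decomposed generic. Suppose there is an $\iota$-ordinary, regular algebraic cuspidal $\pi$ such that $r_\iota(\pi)$ is large and lifts $\rhobar$. Then $\rho$ is modular, by an automorphic representation of the weight of $\rho$.
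\end{thm}

\begin{proof}
\emph{Reductions.} Let $R$ be a conjugation stable set containing the places away from $p$ at which $\rho$ or $\pi$ ramifies. After an allowable base change, A1 and A2 hold with $\nu=\det\rho$, inertia at $R$ acts unipotently under $\rho$, and $\pi$ has Iwahori fixed vectors at $R$. We may also make any given characters at $S_p$ with values in $1+\varpi\cO$ trivial on roots of unity, using unramified local extensions of large $p$-power degree. We do so for the characters $\chi_v$ of $\rho$ and $t_v$ of $\pi$, and for $\nu/\det r_\iota(\pi)$.

The last character then has a residually trivial square root $\mu$. For $p=2$, this is because the obstruction in $H^2(G_F,\pm1)$ is locally trivial. After another base change, $\mu$ is as in \ref{patched}(3).

Add to $R$ the places above a large prime that splits totally in $F(\rhobar,\zeta_{p^2})$. Next compose $F$ with a totally real cyclic extension of its real subfield, of large prime degree, split above $p$ and inert at $R$. Then compose with three suitable imaginary quadratic fields, as in \cite[\S6.5]{ACC}. This multiplies $|R|$ by at most $8$. After choosing $S_0$, all of A1--A5 hold.

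We now have large points $x_\rho$ and $x_\pi$ of $X^1$. Choose $\bQ$ and $y_0$ by \ref{meet}, applied to all pairs $(x_\rho,C)$ and $(x_\pi,C)$ for which the point lies in $X_C$.

\emph{Multiplicities.} For an irreducible closed $Z\subset X^\zeta$ of dimension $D$ through a good point, let $e(Z)$ be the alternating sum of the lengths of the $H_i(\bC^\zeta)$ at its generic point. It is finite by \ref{patched}(1) and \ref{unique}. It is invariant under twisting by $\fT[2](\cO)$, by \ref{patched}(2). So it takes a single value $e(x,C)$ on the components of $Y(x,C)$.

Complete $\bC^1$ at the prime of $\cS$ below $x_\pi$, and take the summand at $x_\pi$. By \ref{patched}(3), this is a non-zero complex of finite free modules in degrees $[d,2d]$, over a regular local ring of dimension $2d+|\bQ|$. Its homology has dimension at most $D-3|S|-1=d+|\bQ|$. By \cite[Lemma 6.2]{CG}, the homology has exactly this dimension and lies in a single degree. Hence $e(x_\pi,C_0)\ne0$ for some $C_0$.

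\emph{Ihara avoidance.} Let $\zeta\neq1$. For $*\in\{1,\zeta\}$, let $\mathcal Z^*$ be the push-forward under \eqref{twist} of the cycle $\sum e(Z)[Z\times\fT]$, summed over the $Z\subset X^*$ through $y_0$. The only point above $y_0$ is $(y_0,1)$. By \ref{unique} all these $Z$ have generic characteristic $0$. So near $y_0$ the specialization of $\sum e(Z)[Z]$ modulo $\varpi$ is the $(D-1)$-dimensional cycle of the complex $\bC^*/\varpi$. Hence $\mathcal Z^1$ and $\mathcal Z^\zeta$ have the same specialization near $y_0$.

Regard them as top dimensional cycles on the spectra of the rings $B^1$ and $B^\zeta$ of \ref{embed} at $y_0$, choosing the two presentations to agree modulo $\varpi$. By \ref{local}(2), $\Spec B^\zeta$ is irreducible, and $\Spec B^1$ has one component $B_C$ for each $C\subset R$. Write $\mathcal Z^\zeta=m[\Spec B^\zeta_{\mathrm{red}}]$ and $\mathcal Z^1=\sum m_C[B_C]$. By \ref{local}(1) and flatness, a component of the special fibre of $B_C$ lies in no other $B_{C'}$. Comparing its coefficients in the two specializations shows that $m_C\ne0$ if and only if $m\ne0$.

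For each of our pairs $(x,C)$, the number $m_C$ is a positive multiple of $e(x,C)$, because $y_0\in Y(x,C)$. So $m_{C_0}\ne0$, and hence $e(x_\rho,C)\ne0$ for any $C$ with $x_\rho\in X_C$. Thus $x_\rho$ lies in the support of $H_*(\bC^1)$, and $\rho$ is modular by \ref{patched}(4).
\end{proof}

\section{The Main Theorem}\label{s:main}

It remains to find a large, ordinary, modular lift of a dihedral mod $2$ representation. We do this in the first subsection. The other two contain the proofs of the theorem and of its corollary.

\subsection{Congruences}

\subsubsection{}\label{curve}
Let $n\ge3$ be odd, let $F$ be a CM field containing $c=\zeta_n+\zeta_n^{-1}$, and let $L/F$ be quadratic. Let $T$ be the torus of elements of norm one in $F[X]/(X^2-cX+1)$. It is an affine conic, and $T[n]$ is a constant cyclic group, generated by $X$.

Let $r\in T(L)$ differ from its conjugate $s$. Let $h$ be an affine linear function over $F$ vanishing on the line through $r$ and $s$. On the projective conic, $h$ has simple zeros at $r,s$ and simple poles at the two points at infinity. Let $\mathcal C$ be the smooth projective curve
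\[y^2=h(x^n),\qquad x\in T,\]
on which $T[n]$ acts. Over $\overline F$ we may identify $T$ with $\mathbb G_m$. Putting $z=r/s$, the curve becomes $y^2=x(x^n-z)(x^n-1)$, of genus $n$.

Decompose $H^1(\mathcal C_{\overline F})=\bigoplus_\chi V_\chi$ under $T[n]$. With a suitable labelling,
\[V_\chi=H^1_c\big((T\smallsetminus\{r,s\})_{\overline F},\,\cL_\chi\otimes\cL_h\big).\]
Here $\cL_\chi$ is the Kummer sheaf of the character $\chi$ of $T[n]$, and $\cL_h$ is the sign sheaf of $\sqrt h$. The four local monodromies are $a^{\pm1},-1,-1$, where $-a$ is a value of $\chi$. None is trivial, so the $V_\chi$ are compatible systems of rank two.

\begin{lem}\label{cong}
\begin{enumerate}
\item Modulo a prime $\lambda$ of odd residue characteristic, $V_\chi$ depends only on $\chi$ modulo $\lambda$.
\item Modulo a prime above $2$, and for $\chi\ne1$, we have $\overline V_\chi\cong\Ind_{G_L}^{G_F}(\cL_{\overline\chi})_r$. If $\chi$ is faithful, every character of $G_L$ of order dividing $n$ is of the form $(\cL_{\overline\chi})_r$, and it depends only on $r$ modulo $n$-th powers.
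\item If $z$ is close enough to $1$ above a finite place $v$, then the Jacobian of $\mathcal C$ has potentially totally toric reduction at $v$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2) the reduction of the sheaf is geometrically non-trivial. So its compactly supported cohomology lies in degree one, and is the reduction of a lattice in $V_\chi$. This gives (1).

Modulo $2$ the sheaf $\cL_h$ is trivial, and $H_c^*(T_{\overline F},\cL_{\overline\chi})=0$. By excision, $\overline V_\chi$ is the sum of the stalks at $r$ and $s$. The stalk at $r$ is $\overline\chi^{\pm1}$ applied to the Kummer class of $r$. The Kummer map $T(L)/T(L)^n\to\Hom(G_L,T[n])$ is bijective, because $H^1(L,T)$ is killed by $2$. This gives (2).

At $z=1$ the curve degenerates to a rational curve with $n$ nodes, which is stable. Since $\overline{M}_n$ is proper over $\Z$, for $z$ close to $1$ the curve $\mathcal C$ has the same stable reduction as this nodal curve. All components of that reduction are rational, which gives (3).
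\end{proof}

We use the following result from \cite{AKT}, in the form given in \cite[Proposition 6.1.5]{CN}.

\begin{thm}\label{five}
Let $F$ be a CM field, and let $\overline r:G_F\to\GL_2(\mathbb F_5)$ be decomposed generic with cyclotomic determinant. There is a solvable CM extension $F'/F$, linearly disjoint from any given finite extension, such that $\overline r|_{G_{F'}}$ is decomposed generic and is the $5$-torsion of a modular elliptic curve over $F'$ with multiplicative reduction at all places above $5$.
\end{thm}

\begin{thm}\label{residual}
Let $F$ be a CM field containing $\zeta_n+\zeta_n^{-1}$. Let $\rhobar:G_F\to\SL_2(\overline{\mathbb F}_2)$ be decomposed generic, with dihedral image of order $2n$, where $n\ge3$ is odd. After an allowable base change, $\rhobar$ has a large lift $r_\iota(\pi)$, with $\pi$ cuspidal, of weight zero and $\iota$-ordinary.
\end{thm}

\begin{proof}
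Write $\rhobar=\Ind_{G_L}^{G_F}\thetabar$ with $\thetabar$ of order $n$. After an allowable base change, $\rhobar$ is trivial at every $v|10n$. Fix a faithful $\chi_0$, and choose $r_0\in T(L)$ giving $\thetabar$ as in \ref{cong}(2). We shall take $r=r_0u^n$. The parameter $u$ ranges over the open subset $\mathcal B$ of $\mathrm{Res}_{L/F}T$ on which $r\ne s$, which is a rational variety. We claim that $u\in\mathcal B(F)$ can be chosen so that:
\begin{enumerate}
\item[(a)] the Jacobian of $\mathcal C$ has potentially totally toric reduction at every $v|10n$;
\item[(b)] for every $\chi$ and every $\lambda|5n$, the reduction of $V_\chi$ modulo $\lambda$ is absolutely irreducible and decomposed generic.
\end{enumerate}

For $v|10n$, the point $r_0$ is an $n$-th power in $T(L\otimes F_v)$. So a non-empty open condition on $u$ at $v$ puts $r$ and $s$ close to $1$, and gives (a) by \ref{cong}(3).

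For (b), regard $V_\chi$ as a local system on $\mathcal B$. Geometrically, up to a twist of finite order, it is the pullback by $z$ of a Gauss hypergeometric system. The monodromies of the latter at $z=0$ and $z=1$ are the Pochhammer matrices (see \cite{DR})
\[\begin{pmatrix}-a&2\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\a-1&1\end{pmatrix}.\]
Since $-a$ has odd order and $\lambda\nmid2$, both $2$ and $a-1$ are non-zero modulo $\lambda$. So the reductions generate an absolutely irreducible group containing a non-trivial transvection. Pulling back to $\mathcal B$ extracts an $n$-th root of $z$. It replaces this group by a normal subgroup that still contains the transvection, and is therefore still irreducible. Hence the geometric monodromy group of $V_\chi$ modulo $\lambda$ on $\mathcal B$ is absolutely irreducible. In particular it contains an element $\gamma$ with distinct eigenvalues.

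Take a large prime $\ell\equiv1\pmod\lambda$ that splits totally in the field of constants of the cover of $\mathcal B$ trivializing this reduction. For each $v|\ell$, Chebotarev's theorem over finite fields gives a point of $\mathcal B$ over the residue field of $v$ with Frobenius conjugate to $\gamma$. If $u$ reduces to these points, $\ell$ shows that the reduction is decomposed generic. We use a different $\ell$ for each pair $(\chi,\lambda)$. Hilbert's irreducibility theorem with weak approximation \cite{Eke} now provides $u$ satisfying all our local conditions, and such that each residual image contains the geometric monodromy group. This proves the claim.

By (a) and non-archimedean uniformization, $V_\chi$ is at each $v|10n$ an extension of $\gamma_v'\epsilon^{-1}$ by $\gamma_v$, with $\gamma_v,\gamma_v'$ of finite order. The monodromy is non-zero when the coefficient prime is not below $v$. So its realizations at primes above $10n$ are nearly ordinary, with $(a_\tau,b_\tau)=(0,1)$. Those that are irreducible are large, since their images contain non-trivial unipotent elements.

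Suppose $V_\chi$ is modular, by $\pi_\chi$ of weight zero. Then $\pi_{\chi,v}$ is a twist of the Steinberg representation at every $v|10n$, by \cite{Var} applied with a coefficient prime not below $v$. So $\pi_\chi$ is $\iota$-ordinary for each prime dividing $10n$ and each $\iota$ \cite[\S5.1]{Ger}. The same reasoning applies at $5$ to the curve in \ref{five}.

We prove that $V_\chi$ is modular of weight zero, by induction on the order of $\chi$. The system $V_1$ is the cohomology of the genus one curve $y^2=h(x)$, and hence of its Jacobian. By (b) and \ref{five}, we can apply \ref{lifting} to it with $p=5$ over a solvable extension, and then descend. For $\chi\neq1$, take a prime $l$ dividing its order, and let $\chi'$ be its part of order prime to $l$. Then $V_\chi$ and $V_{\chi'}$ are congruent modulo a prime above $l$, by \ref{cong}(1). By (b) and induction, \ref{lifting} applies with $p=l$.

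Finally take $\pi=\pi_{\chi_0}$. By \ref{cong}(2), a $2$-adic realization of it lifts $\rhobar$. Replacing $\chi_0$ by a conjugate, we may take this realization to be the one given by $\iota$.
\end{proof}

\subsection{Proof of the main theorem}

Let $\rho$ be as in the theorem. By (3) and solvable descent, we may replace $F$ by $F(\zeta_n+\zeta_n^{-1})$. If this field is totally real, we compose it with an imaginary quadratic field, chosen so that the base change is allowable. The character $\det\rhobar$ has odd order, so after a twist of finite order we may assume that it is trivial.

By (1), the projective image of $\rho$ is infinite. If $\rho$ is not large, it is therefore induced from a character. That character is locally algebraic by (1), and so comes from an algebraic Hecke character. Its automorphic induction is cuspidal because $\rho$ is irreducible, and regular because $a_\tau\ne b_\tau$. So $\rho$ is modular in this case.

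If $\rho$ is large, \ref{residual} provides, after an allowable base change, the automorphic representation required in \ref{lifting} with $p=2$. So $\rho$ is modular over the extension, and hence over $F$.\qed

\subsection{An application to imaginary quadratic fields}

\begin{lem}\label{autogeneric}
Let $\rhobar$ satisfy \textup{(2)}. If $n$ has a prime factor $l\ge[F:\Q]$, then the restriction of $\rhobar$ to $F(\zeta_n+\zeta_n^{-1})$ is decomposed generic.
\end{lem}

\begin{proof}
Let $\widetilde L$ be the normal closure of $L$ over $\Q$. The order of $\Gal(\widetilde L/F)$ divides a power of $2$ times $([F:\Q]-1)!$, so it is prime to $l$. Hence the commutator subgroup of $\Gal(\widetilde L(\zeta_n)/F)$ has order prime to $l$, and this group has no dihedral quotient of order $2l$. So the $l$-part of the ratio of the two characters of $\rhobar|_{G_L}$ is non-trivial on $G_{\widetilde L(\zeta_n)}$.

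Up to inversion, this character has at most $[F:\Q]\le l$ conjugates under $G_\Q$. Their kernels have index at least $l$ and have a common open subgroup, so they do not cover $G_{\widetilde L(\zeta_n)}$. A large prime whose Frobenius lies in $G_{\widetilde L(\zeta_n)}$ and outside all these kernels is as required.
\end{proof}

\subsubsection{Proof of the corollary}
For $F$ imaginary quadratic, \ref{autogeneric} always applies. The restriction in (3) is reducible only if $L\subset F(\zeta_n+\zeta_n^{-1})$. In that case $L$ is generated over $F$ by a real quadratic subfield of $\Q(\zeta_n)$, that is, by $\sqrt m$ for a positive divisor $m\equiv1\pmod4$ of $n$. This was excluded, so (3) holds and the theorem applies.\qed

\end{document}
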